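\documentclass[twoside]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\bad}{{\sf bad}}
\DeclareMathOperator{\dist}{{\sf dist}}
\def\ZZ{\mathbb Z}
\def\eps{\varepsilon}

\begin{document}

\title[Splitting and the Bernoulli Property]{Splitting and the Bernoulli Property for Amenable Groups of Automorphisms of a Compact Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A necessary and sufficient condition is found for an action of a countably infinite amenable group by automorphisms of a compact, metrizable group to be Bernoulli: the action must be faithful and have a topological property called \emph{mean specification}. The compact group need not be abelian, and neither expansiveness nor finiteness of entropy is assumed.

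Mean specification is also shown to be equivalent to the splitting of all skew products over free measure-preserving actions, and to their splitting over any one such action. Lind's splitting theorem for a single ergodic automorphism thereby extends to all amenable groups and acquires a converse. For $\ZZ^d$-actions on compact abelian groups, splitting holds exactly when the action has completely positive entropy.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}
Automorphisms of a compact group preserve Haar measure, and an old problem in ergodic theory is to determine when a group of them acts as a Bernoulli shift. For a single automorphism the answer is ergodicity, by work of Katznelson \cite{Katz}, Lind \cite{Lind77} and Miles and Thomas \cite{MT}. For $\ZZ^d$ acting on a compact abelian group it is completely positive entropy, by a theorem of Rudolph and Schmidt \cite{RS}. For general amenable groups there are sufficient conditions. They apply to particular families of actions and rely on homoclinic points that decay quickly enough to be summed against independent coefficients. Hayes \cite{Hayes} treats square summable decay and explains why that is the limit of the method. The first purpose of this paper is to give a condition that is necessary and sufficient for every countable amenable group and every compact metrizable group.

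The second purpose is to determine when skew products split. Lind proved in \cite{Lind78} that a skew product of a measure-preserving transformation with an ergodic automorphism of a compact abelian group can be turned into the direct product by translating the fibres. His proof rests on a weak form of Bowen's specification property. For $\ZZ^d$-actions with completely positive entropy, specification has been obtained from summable homoclinic points, in the expansive case by Lind and Schmidt \cite{LS} and in certain non-expansive cases by Lind, Schmidt and Verbitskiy \cite{LSV10}. Many such actions have no non-zero summable homoclinic point however, see \cite{LSV13}, and the splitting theorem appears not to have been known for them even when $d=2$.

The two problems turn out to have the same answer. Theorem~\ref{thm:main} shows that Haar measure is a factor of a Bernoulli shift if and only if every skew product over a free action splits, and that this happens if and only if orbit pieces indexed by disjoint F{\o}lner sets can be traced, on average, by a single orbit. It is enough to know that skew products split over one free action, which may have zero entropy. Corollary~\ref{cor:Bernoulli} is the resulting criterion for the Bernoulli property. The criterion is topological. No claim is made here about the question, recorded in \cite{Hayes}, whether it can be replaced by an entropy condition for every amenable group.

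Two of the ideas used are well known. The construction of a solution of the cocycle equation by successive corrections on towers is due to Lind \cite{Lind78}. The gluing of independent copies of a process along blocks is the basis of almost block independence, see Shields \cite{Shields} and \cite{RS}. What is added is that the usual order of deduction can be reversed. The error made in tracing a family of orbit pieces is a subadditive function on a compact group, so that its maximum is at most twice its mean. The Bernoulli property therefore \emph{implies} a form of specification, and this form is still strong enough for splitting. Homoclinic points play no part.

Section~\ref{sec:consequences} draws consequences for general amenable groups. The class of algebraic actions that are factors of Bernoulli shifts is closed under extensions and under topological factor maps, and for actions in this class the mixing measures are dense among the invariant ones. Section~\ref{sec:Zd} combines the main theorem with that of Rudolph and Schmidt to obtain the splitting theorem for $\ZZ^d$, and to reduce the classification of cocycles to the Pinsker factor.

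The results quoted from the literature are collected in Section~\ref{sec:background} and the definitions in Section~\ref{sec:definitions}. The main theorem is proved in Section~\ref{sec:main}.

\section{Amenable Groups in Ergodic Theory}
\label{sec:background}

Throughout, $\Gamma$ is a countably infinite amenable group. An \emph{algebraic action} is an action $\alpha$ of $\Gamma$ by continuous automorphisms $\alpha_g$ of a compact, metrizable group $X$, which is not assumed to be abelian. The Haar probability measure on $X$ is denoted by $m$, and $\rho$ is a compatible, bi-invariant metric on $X$ bounded by~$1$.

Given a finite set $K\subset\Gamma$ and $\delta>0$, a non-empty finite set $F\subset\Gamma$ is \emph{$(K,\delta)$-invariant} if
$$
\left|\left\{g\in F\mid Kg\not\subset F\right\}\right|\leq\delta|F|.
$$
This property is preserved when $F$ is translated on the right.

\subsection{Bernoulli shifts and their factors}
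For any set $A$, the group $\Gamma$ acts on $A^\Gamma$ by $(g\omega)_h=\omega_{hg}$. When $A$ is a standard probability space and $A^\Gamma$ has the product measure, this action is a \emph{Bernoulli shift}. It is mixing, and is essentially free unless the measure on $A$ is a point mass. Every Bernoulli shift is a factor of
$$
\Omega:=[0,1]^\Gamma,
$$
where $[0,1]$ has Lebesgue measure. A measure-preserving action will be called a \emph{Bernoulli factor} if it is a factor of $\Omega$. When this term is applied to an algebraic action, the measure is $m$.

The next two results are needed only to pass from Bernoulli factors to Bernoulli shifts, and to recognize free actions.

\begin{theorem}
\label{thm:quoted}
\begin{enumerate}
\item {\rm (Ornstein and Weiss \cite{OW87})} An essentially free Bernoulli factor is isomorphic to a Bernoulli shift, possibly of infinite entropy. \label{thm:quotedi}
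\item {\rm (Tucker-Drob \cite{TD})} For every mixing action of $\Gamma$ on a standard probability space there is a finite normal subgroup of $\Gamma$ that is the stabilizer of almost every point. \label{thm:quotedii}
\end{enumerate}
\end{theorem}

\subsection{Free actions and finite subrelations}
\label{sec:subrelations}
A \emph{free base} is an essentially free, measure-preserving action of $\Gamma$ on a standard probability space $(Z,\mu)$. It need not be ergodic. Invariant null sets will be discarded as required, so that the action is free, maps are Borel, and identities between them hold everywhere.

A \emph{finite subrelation} is a Borel equivalence relation $R$ on $Z$ whose classes are finite and contained in $\Gamma$-orbits. Put
$$
F_R(z):=\left\{g\in\Gamma\mid (z,gz)\in R\right\},
$$
and note that $F_R(gz)=F_R(z)g^{-1}$ for $g\in F_R(z)$. A finite subrelation has a Borel \emph{transversal} $B$, meeting each class once. Since the action is free and preserves $\mu$,
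\begin{equation}
\label{eq:unfold}
\int_Z f\,d\mu=\int_B\sum_{g\in F_R(z)}f(gz)\,d\mu(z)
\end{equation}
for every bounded Borel function $f$. An \emph{exhaustion} is an increasing sequence $(R_n)$ of finite subrelations whose union is the orbit relation.

\begin{theorem}[\cite{OW80}, see also \cite{CFW}]
\label{thm:hyperfinite}
Up to a null set, every free base has an exhaustion and has the same orbits as a single invertible Borel transformation.
\end{theorem}

Denote by $\bad(R,K,\delta)$ the set of $z$ for which $F_R(z)$ is not $(K,\delta)$-invariant. It is a union of $R$-classes.

\begin{lemma}
\label{lem:bad}
If $(R_n)$ is an exhaustion, then $\mu(\bad(R_n,K,\delta))\to0$ for every finite set $K\subset\Gamma$ and every $\delta>0$.
\end{lemma}
\begin{proof}
Let $f_n$ be the indicator function of $\{z\mid K\not\subset F_{R_n}(z)\}$, so that $\int f_n\,d\mu\to0$. For $g\in F_{R_n}(z)$, we have $f_n(gz)=1$ exactly when $Kg\not\subset F_{R_n}(z)$. The average of $f_n$ over each class in $\bad(R_n,K,\delta)$ therefore exceeds $\delta$, and (\ref{eq:unfold}) gives $\delta\,\mu(\bad(R_n,K,\delta))\leq\int f_n\,d\mu$.
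\end{proof}

\subsection{Polish group actions}
The following form of the open mapping theorem will be applied to a space of cocycles.

\begin{theorem}[Effros \cite{Effros}]
\label{thm:Effros}
Let a Polish group $\mathcal G$ act continuously on a Polish space, and suppose that the orbit of the point $c$ is not meagre. Then $b\mapsto b\cdot c$ is an open map from $\mathcal G$ onto that orbit with its relative topology.
\end{theorem}

\section{Cocycles and Mean Specification}
\label{sec:definitions}

The two properties to be compared with the Bernoulli property are defined in this section.

\begin{definition}
\label{defn:cocycle}
Let $\alpha$ be an algebraic action on $X$ and let $\Gamma$ act on the standard probability space $(Z,\mu)$, preserving $\mu$.
\begin{enumerate}
\item A \emph{cocycle} over $Z$ is a measurable map $c:\Gamma\times Z\to X$ such that
$$
c(gh,z)=c(g,hz)\,\alpha_g(c(h,z)).
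$$
\item The \emph{skew product} defined by $c$ is the action on $(Z\times X,\mu\times m)$ given by
$$
T_g(z,x)=\left(gz,\,c(g,z)\alpha_g(x)\right).
$$
\item A \emph{solution} for $c$ is a measurable map $b:Z\to X$ such that
\begin{equation}
\label{eq:solution}
b(gz)=c(g,z)\,\alpha_g(b(z))
\end{equation}
for all $g$ and almost all $z$. If a solution exists, then $c$ is a \emph{coboundary} and the skew product \emph{splits}.
\end{enumerate}
\end{definition}

Equation (\ref{eq:solution}) says that the graph of $b$ is invariant under the skew product. When it holds, $(z,x)\mapsto(z,b(z)x)$ is an isomorphism from the direct product action onto the skew product. The solutions for the trivial cocycle are the equivariant maps $Z\to X$.

Invariant subgroups give rise to skew products in a standard way.

\begin{lemma}
\label{lem:subgroup}
Let $\beta$ be an algebraic action on $Y$, let $N$ be a closed, invariant subgroup, and let $s:Y/N\to Y$ be a Borel section of the quotient map. Then
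$$
c(g,z):=s(gz)^{-1}\beta_g(s(z))
$$
is an $N$-valued cocycle over $Y/N$, and $(z,x)\mapsto s(z)x$ is an isomorphism from its skew product onto $\beta$.
\end{lemma}
\begin{proof}
The map is a Borel bijection $Y/N\times N\to Y$. It carries the product of the quotient measure and the Haar measure of $N$ to the Haar measure of $Y$, and $\beta_g(s(z)x)=s(gz)\,c(g,z)\beta_g(x)$.
\end{proof}

For a finite set $F\subset\Gamma$ and $x,y\in X$, put
$$
\rho_F(x,y):=\sum_{g\in F}\rho(\alpha_g(x),\alpha_g(y)).
$$

\begin{definition}
\label{defn:spec}
The action $\alpha$ has \emph{mean specification} if, for every $\eps>0$, there are a finite set $K\subset\Gamma$ and $\delta>0$ with the following property. Whenever $F_1,\dots,F_k$ are pairwise disjoint, $(K,\delta)$-invariant sets and $x_1,\dots,x_k\in X$, there is $x\in X$ such that
\begin{equation}
\label{eq:spec}
\sum_{i=1}^k\rho_{F_i}(x,x_i)\leq\eps\sum_{i=1}^k|F_i|.
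\end{equation}
Such a pair $(K,\delta)$ is said to be \emph{adapted to $\eps$}. It is not allowed to depend on $k$.
\end{definition}

\begin{remark}
\label{rem:spec}
{\it (a)\/} The definition makes sense for any continuous action on a compact metric space. Several averaged tracing properties have been studied for single maps, see the survey \cite{KLO}.\\
{\it (b)\/} Mean specification passes to topological factors, and in particular does not depend on the metric. Indeed, let $\pi$ be a continuous, equivariant map onto a compact space with metric $\rho'$. For each $\eta>0$ there is $C>0$ with $\rho'(\pi x,\pi y)\leq\eta+C\rho(x,y)$ for all $x,y$. A pair adapted to $\eta/C$ is then adapted to $2\eta$ in the factor.\\
{\it (c)\/} An action has \emph{weak specification} in the sense of Chung and Li \cite{CL} if, for every $\eps>0$, there is a finite set $K$ such that orbit pieces on finite sets $F_i'$ with $KF_i'\cap F_j'=\emptyset$ for $i\neq j$ can all be traced to within $\eps$, at every site, by one orbit. Taking $F_i'=\{g\in F_i\mid Kg\subset F_i\}$ shows that $(K,\eps)$ is then adapted to $2\eps$. Weak specification thus implies mean specification.
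\end{remark}

\section{Splitting and the Bernoulli Property}
\label{sec:main}

An algebraic action $\alpha$ on $X$ is fixed in this section. Three implications are proved separately and are then assembled in Theorem~\ref{thm:main}.

\subsection{Specification for Bernoulli factors}
Independence shows that a random family of orbit pieces can be traced, and the group structure extends this to every family.

\begin{proposition}
\label{prop:BtoS}
If $\alpha$ is a Bernoulli factor, then it has mean specification.
\end{proposition}
\begin{proof}
Let $\varphi:\Omega\to X$ be equivariant with distribution $m$, let $\eps>0$, and put $\delta=\eps/6$. Choose a finite set $K\subset\Gamma$ and a measurable map $\psi:\Omega\to X$, depending only on the coordinates in $K$, such that $\mathbb E\,\rho(\varphi,\psi)\leq\delta$. It will be shown that $(K,\delta)$ is adapted to $\eps$.

Let $F_1,\dots,F_k$ be disjoint and $(K,\delta)$-invariant, and put $n=\sum|F_i|$. Define a continuous function on the compact group $X^k$ by
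$$
D(y_1,\dots,y_k):=\min_{x\in X}\sum_{i=1}^k\rho_{F_i}(x,y_i).
$$
Take independent random points $\omega^1,\dots,\omega^k$ of $\Omega$. Let $\omega$ agree with $\omega^i$ on $F_i$ for each $i$, and with $\omega^1$ outside $\bigcup F_i$. Then $\omega$ also has the product distribution. If $g\in F_i$ and $Kg\subset F_i$, then $\psi(g\omega)=\psi(g\omega^i)$, and so
$$
\mathbb E\,\rho\left(\alpha_g(\varphi(\omega)),\alpha_g(\varphi(\omega^i))\right)=\mathbb E\,\rho\left(\varphi(g\omega),\varphi(g\omega^i)\right)\leq2\delta.
$$
At most $\delta|F_i|$ other elements lie in $F_i$, and each contributes at most $1$. Since $(\varphi(\omega^1),\dots,\varphi(\omega^k))$ has distribution $m^k$, using $\varphi(\omega)$ as a candidate in the minimum gives
\begin{equation}
\label{eq:mean}
\int_{X^k}D\,dm^k\leq3\delta n.
\end{equation}

Because $\rho$ is bi-invariant and each $\alpha_g$ is a homomorphism,
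$$
\rho_F(xx',yy')\leq\rho_F(x,y)+\rho_F(x',y').
$$
Hence $D(\mathbf y\mathbf y')\leq D(\mathbf y)+D(\mathbf y')$ for $\mathbf y,\mathbf y'\in X^k$. For any $\mathbf x\in X^k$ it follows that
$$
D(\mathbf x)\leq\int_{X^k}\left(D(\mathbf x\mathbf y^{-1})+D(\mathbf y)\right)dm^k(\mathbf y)\leq6\delta n=\eps n,
$$
by (\ref{eq:mean}) and because $\mathbf y\mapsto\mathbf x\mathbf y^{-1}$ preserves $m^k$. This is (\ref{eq:spec}).
\end{proof}

\subsection{Solving the cocycle equation}
Let $(Z,\mu)$ be a free base and $c$ a cocycle over it. Given a finite subrelation $R$, call a Borel map $b:Z\to X$ an \emph{$R$-solution} if (\ref{eq:solution}) holds whenever $g\in F_R(z)$. Every Borel map $z\mapsto x(z)$ on a transversal $B$ for $R$ extends to an $R$-solution by the formula
\begin{equation}
\label{eq:extend}
(gz,b(gz))=T_g(z,x(z)),\qquad(z\in B,\ g\in F_R(z)).
\end{equation}
In particular, $R$-solutions exist. The distance between two measurable maps $b,b':Z\to X$ is
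$$
\dist(b,b'):=\int_Z\rho(b(z),b'(z))\,d\mu(z).
$$

\begin{lemma}
\label{lem:step}
Suppose that $(K,\delta)$ is adapted to $\eps$ and that $R\subset R'$ are finite subrelations. For every $R$-solution $b$ there is an $R'$-solution $b'$ with
$$
\dist(b,b')\leq2\eps+\mu(\bad(R,K,\delta)).
$$
\end{lemma}
\begin{proof}
Let $B$ be a transversal for $R'$ and let $\chi$ be the indicator function of $\bad(R,K,\delta)$. Fix $z\in B$. The set $F_{R'}(z)$ is partitioned into sets $F_1,\dots,F_k$ such that each $F_iz$ is an $R$-class. For $g\in F_i$ we have $F_i=F_R(gz)g$, so that $F_i$ is $(K,\delta)$-invariant exactly when $\chi(gz)=0$.

Since $b$ is an $R$-solution, $T_g^{-1}(gz,b(gz))$ is the same point, $(z,x_i)$ say, for all $g\in F_i$. Thus $b(gz)=c(g,z)\alpha_g(x_i)$ for these $g$, and left invariance of $\rho$ gives
$$
\sum_{g\in F_i}\rho\left(c(g,z)\alpha_g(x),b(gz)\right)=\rho_{F_i}(x,x_i),\qquad(x\in X).
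$$
Apply (\ref{eq:spec}) to those $F_i$ that are $(K,\delta)$-invariant and use the bound $\rho\leq1$ on the others. This yields $x\in X$ such that
\begin{equation}
\label{eq:step}
\sum_{g\in F_{R'}(z)}\rho\left(c(g,z)\alpha_g(x),b(gz)\right)<\sum_{g\in F_{R'}(z)}\left(2\eps+\chi(gz)\right).
\end{equation}

The set of $x$ satisfying (\ref{eq:step}) is open. Fix a dense sequence in $X$ and let $x(z)$ be its first term in this set. Then $z\mapsto x(z)$ is Borel on $B$ and extends, as in (\ref{eq:extend}), to an $R'$-solution $b'$. Integrating (\ref{eq:step}) over $B$ and applying (\ref{eq:unfold}) gives the estimate.
\end{proof}

\begin{proposition}
\label{prop:StoC}
Suppose that $\alpha$ has mean specification. Let $(R_n)$ be an exhaustion of a free base and let $\eps>0$. Then there is $n$ such that, for every cocycle, each $R_n$-solution is within distance $\eps$ of a solution. In particular, every cocycle over a free base is a coboundary.
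\end{proposition}
\begin{proof}
For $j\geq1$ put $\eps_j=2^{-j}\eps/3$ and let $(K_j,\delta_j)$ be adapted to $\eps_j$. By Lemma~\ref{lem:bad} there are $n_1<n_2<\cdots$ with $\mu(\bad(R_{n_j},K_j,\delta_j))\leq\eps_j$. Take $n=n_1$.

Starting from an $R_{n_1}$-solution $b_1$, Lemma~\ref{lem:step} produces $R_{n_j}$-solutions $b_j$ with $\dist(b_j,b_{j+1})\leq3\eps_j$. These distances sum to at most $\eps$, and so $(b_j)$ converges almost everywhere to a map $b$ with $\dist(b_1,b)\leq\eps$. For given $g$ and $z$, the element $g$ belongs to $F_{R_{n_j}}(z)$ for all large $j$, and then $b_j$ satisfies (\ref{eq:solution}) at $(g,z)$. Passing to the limit shows that $b$ is a solution. The last claim follows because exhaustions and $R_n$-solutions exist.
\end{proof}

\subsection{Recovering specification from one base}
Let $(Z,\mu)$ be a free base. The measurable maps $Z\to X$, identified when equal almost everywhere, form a Polish group $\mathcal G$ under pointwise multiplication and the metric $\dist$. The cocycles over $Z$ form a closed subset $\mathcal C$ of $\mathcal G^\Gamma$, and hence a Polish space. Conjugating skew products by the maps $(z,x)\mapsto(z,b(z)x)$ defines a continuous action of $\mathcal G$ on $\mathcal C$, namely,
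$$
(b\cdot c)(g,z)=b(gz)\,c(g,z)\,\alpha_g(b(z))^{-1}.
$$
The coboundaries are the orbit of the trivial cocycle, $\mathbf 1$.

\begin{lemma}
\label{lem:stable}
Suppose that the set of coboundaries is not meagre in $\mathcal C$. Then for every $\theta>0$ there are a finite, symmetric set $K\subset\Gamma$ and $\eta>0$ such that each $b\in\mathcal G$ satisfying
\begin{equation}
\label{eq:almost}
\int_Z\rho\left(b(hz),\alpha_h(b(z))\right)d\mu(z)<\eta,\qquad(h\in K),
\end{equation}
is within distance $\theta$ of an equivariant map.
\end{lemma}
\begin{proof}
By Theorem~\ref{thm:Effros}, $\{b'\cdot\mathbf 1\mid\dist(b',1)<\theta\}$ is a neighbourhood of $\mathbf 1$ in the set of coboundaries. Condition (\ref{eq:almost}) says that $b\cdot\mathbf 1$ lies in a basic neighbourhood of $\mathbf 1$. For suitable $K$ and $\eta$ it therefore implies that $b\cdot\mathbf 1=b'\cdot\mathbf 1$ with $\dist(b',1)<\theta$. Then $a:=(b')^{-1}b$ fixes $\mathbf 1$, which means that it is equivariant, and $\dist(a,b)<\theta$.
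\end{proof}

The union of the sets $F_i$ in Definition~\ref{defn:spec} need not tile $\Gamma$. Copies of it are therefore placed in $Z$ with small overlaps, by the greedy procedure that underlies the quasi-tilings of \cite{OW87}.

\begin{proposition}
\label{prop:CtoS}
If the set of coboundaries over some free base is not meagre in $\mathcal C$, then $\alpha$ has mean specification.
\end{proposition}
\begin{proof}
Let $0<\eps\leq1/2$. Take $K$ and $\eta$ from Lemma~\ref{lem:stable} with $\theta=\eps^2$, and put $\delta=\eta/5$. It will be shown that $(K,\delta)$ is adapted to $2\eps$. Let $F_1,\dots,F_k$ be disjoint, $(K,\delta)$-invariant sets with union $F$, and let $x_1,\dots,x_k\in X$.

Since the action is free, $Z$ has a countable Borel partition $B_1,B_2,\dots$ such that, for each $j$, the sets $gB_j$ with $g\in F$ are pairwise disjoint. Put $U_0=\emptyset$ and define recursively
$$
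A_j:=\left\{z\in B_j\mid|Fz\cap U_{j-1}|\leq\eps|F|\right\},\qquad U_j:=U_{j-1}\cup FA_j.
$$
Let $A=\bigcup A_j$ and $U=\bigcup U_j$. Every $z\in Z$ satisfies $|Fz\cap U|\geq\eps|F|$, whether or not it belongs to $A$, and integrating over $z$ gives $\mu(U)\geq\eps$. Also $U=FA$ and $\mu(U_j\setminus U_{j-1})\geq(1-\eps)|F|\mu(A_j)$. Therefore
\begin{equation}
\label{eq:density}
\eps\leq|F|\,\mu(A)\leq2.
\end{equation}

A point of $U_j\setminus U_{j-1}$ has a unique expression $gz$ with $z\in A_j$ and $g\in F$. Define $b(gz)=\alpha_g(x_i)$ at that point, where $g\in F_i$, and define $b$ to be the identity element outside $U$. To check (\ref{eq:almost}), put
$$
\partial:=\bigcup_{i=1}^k\left\{g\in F_i\mid Kg\not\subset F_i\right\}\quad\text{and}\quad E:=\bigcup_{g\in\partial}gA.
$$
Then $\mu(E)\leq\delta|F|\mu(A)\leq2\delta$. Suppose that $h\in K$ and that neither $w$ nor $hw$ lies in $E$. If $w=gz$ with $z\in A_j$ and $g\in F_i$, then $hw=(hg)z$ with $hg\in F_i$. The same holds with $w$ and $hw$ exchanged, because $K$ is symmetric. Hence $w$ and $hw$ belong to the same sets $FA_j$, and it follows that $b(hw)=\alpha_h(b(w))$. The integral in (\ref{eq:almost}) is thus at most $4\delta<\eta$, and there is an equivariant map $a$ with $\dist(a,b)\leq\eps^2$.

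If $z\in A_j$, $g\in F_i$ and $gz\notin U_{j-1}$, then
$$
\rho\left(\alpha_g(a(z)),\alpha_g(x_i)\right)=\rho(a(gz),b(gz)).
$$
Each point of $U$ arises exactly once as such a point $gz$, and for each $z\in A$ at most $\eps|F|$ elements $g\in F$ are left out. Consequently, by (\ref{eq:density}),
$$
\int_A\sum_{i=1}^k\rho_{F_i}(a(z),x_i)\,d\mu(z)\leq\eps^2+\eps|F|\mu(A)\leq2\eps|F|\mu(A).
$$
Since $\mu(A)>0$, there is $z\in A$ for which $x=a(z)$ satisfies (\ref{eq:spec}) with $2\eps$ in place of $\eps$.
\end{proof}

\subsection{Characterizations of the Bernoulli property}
The remaining implication uses just one cocycle, that obtained by embedding $X$ in the shift $X^\Gamma$.

\begin{theorem}
\label{thm:main}
Let $\alpha$ be an action of a countably infinite amenable group by continuous automorphisms of a compact, metrizable group $X$. The following are equivalent:
\begin{enumerate}
\item $\alpha$, with Haar measure, is a factor of a Bernoulli shift; \label{thm:main1}
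\item $\alpha$ has mean specification; \label{thm:main2}
\item every skew product over every free base splits; \label{thm:main3}
\item every skew product over every free base is isomorphic, as a measure-preserving action, to the direct product; and \label{thm:main4}
\item over some free base, the coboundaries are not meagre among the cocycles. \label{thm:main5}
\end{enumerate}
\end{theorem}
\begin{proof}
Proposition~\ref{prop:BtoS} shows that (\ref{thm:main1}) implies (\ref{thm:main2}), and Proposition~\ref{prop:StoC} that (\ref{thm:main2}) implies (\ref{thm:main3}). Condition (\ref{thm:main3}) implies (\ref{thm:main4}), and it implies (\ref{thm:main5}) by the Baire category theorem. Proposition~\ref{prop:CtoS} shows that (\ref{thm:main5}) implies (\ref{thm:main2}).

Assume (\ref{thm:main4}). The map $\iota:x\mapsto(\alpha_h(x))_{h\in\Gamma}$ is an equivariant isomorphism from $X$ onto a closed, shift-invariant subgroup of $X^\Gamma$. By Lemma~\ref{lem:subgroup}, $X^\Gamma\times\Omega$ is a skew product with fibre $X$ over
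$$
Z:=\left(X^\Gamma/\iota(X)\right)\times\Omega.
$$
This base is free because $\Omega$ is. Hence the Bernoulli shift $X^\Gamma\times\Omega$ is isomorphic to the direct product $Z\times X$, and projecting onto $X$ proves (\ref{thm:main1}).
\end{proof}

\begin{corollary}
\label{cor:Bernoulli}
An algebraic action on a non-trivial group is isomorphic to a Bernoulli shift if and only if it is faithful and has mean specification.
\end{corollary}
\begin{proof}
A non-trivial Bernoulli shift is faithful, and so necessity follows from the theorem. Conversely, an action with mean specification is a Bernoulli factor and hence is mixing. The finite normal subgroup in Theorem~\ref{thm:quoted}(\ref{thm:quotedii}) fixes almost every point of $X$, and therefore every point. It is trivial if the action is faithful, and Theorem~\ref{thm:quoted}(\ref{thm:quotedi}) then applies.
\end{proof}

Freeness of the base cannot be omitted from Theorem~\ref{thm:main}(\ref{thm:main3}).

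\begin{example}
\label{ex:notfree}
Let $\Gamma=\ZZ^2$ and let $X$ be the quotient of $(\ZZ/2\ZZ)^{\ZZ^2}$ by the constant functions, written additively. The shift on $X$ is a Bernoulli factor. Denote by $\Delta_1$ and $\Delta_2$ the difference operators in the coordinate directions, and put $q(n_1,n_2)=n_1\bmod2$. Since $\Delta_1q=1$ is constant, there is a cocycle over the one-point space with $c(e_1)=0$ and with $c(e_2)$ the class of $q$. A solution would be represented by a function $b$ such that $\Delta_1b$ and $\Delta_2b-q$ are both constant. The first condition gives $\Delta_2\Delta_1b=0$ and the second gives $\Delta_1\Delta_2b=1$. Hence there is no solution.
\end{example}

\section{Subgroups, Factors and Invariant Measures}
\label{sec:consequences}

Each of the conditions in Theorem~\ref{thm:main} has permanence properties that are not evident for the others.

\subsection{Extensions}
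Splitting gives control of extensions.

\begin{corollary}
\label{cor:extension}
Let $\alpha$ be an algebraic action on $X$, and let $N$ be a closed, invariant subgroup on which $\alpha$ is a Bernoulli factor.
\begin{enumerate}
\item If the action on $X/N$ is essentially free, then the quotient map has an equivariant measurable section, defined almost everywhere, and $\alpha$ is isomorphic to the direct product of the actions on $X/N$ and $N$. \label{cor:extensioni}
\item If the action on $X/N$ is a Bernoulli factor, then so is $\alpha$. \label{cor:extensionii}
\end{enumerate}
\end{corollary}
\begin{proof}
Let $s$ and $c$ be as in Lemma~\ref{lem:subgroup}.

(\ref{cor:extensioni}) The cocycle $c$ has a solution $b$, and $z\mapsto s(z)b(z)$ is an equivariant section. The isomorphism is $(z,x)\mapsto s(z)b(z)x$.

(\ref{cor:extensionii}) Regard $c$ as a cocycle over the free base $(X/N)\times\Omega$. Since it is a coboundary, $X\times\Omega$ is isomorphic to $(X/N)\times\Omega\times N$, which is a Bernoulli factor.
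\end{proof}

\begin{example}
\label{ex:products}
For $f$ in the integral group ring $\ZZ\Gamma$, let $X_f$ be the dual of $\ZZ\Gamma/\ZZ\Gamma f$. If right multiplication by $f'$ is injective on $\ZZ\Gamma$, then $\ZZ\Gamma f'/\ZZ\Gamma ff'\cong\ZZ\Gamma/\ZZ\Gamma f$, and duality gives an exact sequence
$$
0\to X_{f'}\to X_{ff'}\to X_f\to0.
$$
The non-zero-divisors $f$ for which $X_f$ is a Bernoulli factor therefore form a multiplicative semigroup. In particular, all products of the examples in \cite{Hayes} over a given amenable group define Bernoulli factors, whether or not the product has a square summable inverse.
\end{example}

An \emph{affine action} with linear part $\alpha$ is an action on $X$ of the form $x\mapsto c(g)\alpha_g(x)$. Example~\ref{ex:notfree} shows that it may have no fixed point, even when $\alpha$ is a Bernoulli factor.

\begin{corollary}
\label{cor:affine}
If $\alpha$ is a Bernoulli factor, then so is every affine action with linear part $\alpha$.
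\end{corollary}
\begin{proof}
The product of $\Omega$ with the affine action is a skew product over $\Omega$. It is therefore isomorphic to the product of $\Omega$ with $\alpha$.
\end{proof}

\subsection{Topological factors}
The next statement is immediate from Theorem~\ref{thm:main} and Remark~\ref{rem:spec}. The factor map in it need not be a homomorphism or preserve any given measure.

\begin{corollary}
\label{cor:topological}
An algebraic action is a Bernoulli factor if it is a topological factor of an action with weak specification, or of an algebraic action that is a Bernoulli factor. \qed
\end{corollary}

\subsection{Invariant measures}
The estimate in Proposition~\ref{prop:StoC} is informative even for the trivial cocycle.

\begin{proposition}
\label{prop:dense}
Suppose that the algebraic action $\alpha$ is a Bernoulli factor. Then every $\alpha$-invariant Borel probability measure on $X$ is a weak$^*$ limit of invariant measures that are Bernoulli factors. In particular, the mixing measures are dense in the simplex of invariant measures.
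\end{proposition}
\begin{proof}
Let $\nu$ be invariant and let $Z$ be the Bernoulli shift $\Omega\times(X,\nu)^\Gamma$. Choose an exhaustion $(R_n)$ of $\Omega$. Relating $(\omega,y)$ to $(g\omega,gy)$ when $g\in F_{R_n}(\omega)$ defines an exhaustion $(\tilde R_n)$ of $Z$. Given $\eps>0$, take $n$ as in Proposition~\ref{prop:StoC} for this exhaustion, and let $B\subset\Omega$ be a transversal for $R_n$. Then
$$
b(g\omega,gy):=\alpha_g(y_{1_\Gamma}),\qquad(\omega\in B,\ g\in F_{R_n}(\omega),\ y\in X^\Gamma),
$$
is an $\tilde R_n$-solution for the trivial cocycle. It has distribution $\nu$, by (\ref{eq:unfold}) and the invariance of $\nu$. There is an equivariant map $a:Z\to X$ with $\dist(a,b)\leq\eps$. The distribution of $a$ is a Bernoulli factor, and its integral against any $1$-Lipschitz function differs from that of $\nu$ by at most $\eps$.
\end{proof}

\section{Commuting Automorphisms}
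\label{sec:Zd}

In this section $X$ is abelian. The cocycles over $Z$ then form a Polish group, and its quotient by the subgroup of coboundaries is denoted by $H^1(Z,X)$. The first result holds for every countably infinite amenable group.

\begin{proposition}
\label{prop:reduction}
Let $N$ be a closed, invariant subgroup of $X$ on which $\alpha$ is a Bernoulli factor, and let $Z$ be a free base. Then the natural map $H^1(Z,X)\to H^1(Z,X/N)$ is an isomorphism.
\end{proposition}
\begin{proof}
Suppose that the image of $c$ in $X/N$ has a solution, and lift it to a measurable map $b:Z\to X$. Then $b^{-1}\cdot c$ takes values in $N$ and so is a coboundary, by Theorem~\ref{thm:main}. Hence the map is injective.

Let $\bar c$ be an $X/N$-valued cocycle. By Theorem~\ref{thm:hyperfinite} there is a transformation $Sz=\gamma(z)z$, with $\gamma:Z\to\Gamma$ Borel, that has the same orbits as $\Gamma$. Choose a Borel map $u:Z\to X$ lifting $z\mapsto\bar c(\gamma(z),z)$ and put
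$$
\tilde S(z,x):=\left(Sz,\,u(z)\alpha_{\gamma(z)}(x)\right).
$$
Since the orbits are infinite, for each $g$ and $z$ there is a unique integer $n(g,z)$ with $gz=S^{n(g,z)}z$. Then $T_g(z,x):=\tilde S^{n(g,z)}(z,x)$ defines an action of $\Gamma$. On the fibre over $z$, the map $T_g$ is an automorphism $\alpha_h$ followed by a translation, where $hz=gz$. Freeness gives $h=g$, so that $T$ is the skew product of a cocycle $c$. The image of $c$ in $X/N$ agrees with $\bar c$ at all pairs $(\gamma(z),z)$, and hence everywhere.
\end{proof}

Now let $\Gamma=\ZZ^d$. An action has \emph{completely positive entropy} if all of its non-trivial measurable factors have positive entropy, which is the case for every Bernoulli factor. Two further results about algebraic $\ZZ^d$-actions on compact, metrizable abelian groups are needed. Lind, Schmidt and Ward showed that there is a closed, invariant subgroup $X_+$ such that the action on $X_+$ has completely positive entropy and the action on $X/X_+$, which is the Pinsker factor, has zero entropy, see \cite[Section~6]{LSW}. Rudolph and Schmidt \cite{RS} showed that an algebraic action with completely positive entropy is isomorphic to a Bernoulli shift.

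\begin{theorem}
\label{thm:Zd}
Let $\alpha$ be an action of $\ZZ^d$, $d\geq1$, by automorphisms of a compact, metrizable abelian group $X$, and let $Z$ be any free base.
\begin{enumerate}
\item If $\alpha$ has completely positive entropy, then it has mean specification and every skew product over $Z$ splits. \label{thm:Zdi}
\item Otherwise $\alpha$ does not have mean specification and $H^1(Z,X)$ is uncountable. \label{thm:Zdii}
\item In either case, $H^1(Z,X)\cong H^1(Z,X/X_+)$. \label{thm:Zdiii}
\end{enumerate}
\end{theorem}
\begin{proof}
By \cite{RS}, completely positive entropy is equivalent to Theorem~\ref{thm:main}(\ref{thm:main1}), and (\ref{thm:Zdi}) follows. If it fails, then so does mean specification, and the coboundaries form a meagre subgroup of the Polish group of cocycles. Such a subgroup has uncountable index, which proves (\ref{thm:Zdii}). Part (\ref{thm:Zdiii}) is Proposition~\ref{prop:reduction} with $N=X_+$.
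\end{proof}

Part (\ref{thm:Zdi}) applies, for instance, to $X_f$ with $f=3-u-u^{-1}-v-v^{-1}$. This polynomial is irreducible and is not generalized cyclotomic, so that $X_f$ has completely positive entropy by \cite{LSW}. It vanishes along a curve in the unit torus, so that $X_f$ has no non-zero summable homoclinic point by \cite{LSV13}.

Ward showed in \cite{Ward} that expansive algebraic $\ZZ^2$-actions are Bernoulli relative to the Pinsker factor, while Boyle and Schraudner showed in \cite{BS} that this factor need not split off topologically. For mixing actions it always splits off by a measurable translation of the fibres.

\begin{corollary}
\label{cor:Pinsker}
If the action in Theorem~\ref{thm:Zd} is mixing, then $X\to X/X_+$ has an equivariant measurable section $s$. The map $(z,x)\mapsto s(z)x$ is an isomorphism onto $\alpha$ from the direct product of the Pinsker factor and the Bernoulli action on $X_+$.
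\end{corollary}
\begin{proof}
The claim is trivial if $X_+=X$. Otherwise the action on $X/X_+$ is a non-trivial mixing action. For $g\neq0$ the fixed points of $g$ in $X/X_+$ then form a null set, since $g$ acts ergodically and is not the identity. The action on $X/X_+$ is therefore essentially free, and Corollary~\ref{cor:extension}(\ref{cor:extensioni}) applies.
\end{proof}

\begin{remark}
In Theorem~\ref{thm:quoted}(\ref{thm:quotedii}) the measure is understood not to be a point mass. That is the case in Corollary~\ref{cor:Bernoulli}, the only place where the result is used.
\end{remark}

\end{document}
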